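\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\defn}[1]{\textbf{#1}}
\DeclareMathOperator{\avd}{avd}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\SDP}{SDP}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Tight Average Distortion for Embeddings of\\ Negative Type Metrics into $\ell_1$\\
{\large With applications to uniform sparsest cut and expander flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
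For every $n$, we construct an $n$-point metric of negative type whose non-expansive embeddings into $\ell_1$ all have average distortion $\Omega(\sqrt{\log n})$. This matches the 2004 upper bound of Arora, Rao, and Vazirani up to a constant factor.

There are two consequences. The integrality gap of the Goemans--Linial semidefinite program for uniform sparsest cut is $\Theta(\sqrt{\log n})$. Also, the factor $\sqrt{\log n}$ lost by expander flow certificates is unavoidable.
\end{abstract}

\paragraph{AI Disclosure.} This paper, including its proofs, was produced by an AI model. It has not been refereed or formally verified.

\section{Introduction}

Let $(V,d)$ be a finite metric space. A map $F:V\to\ell_1$ is \defn{non-expansive} if $\|F(x)-F(y)\|_1\le d(x,y)$ for all $x,y\in V$, and its \defn{average distortion} is then
\[
\avd(F):=\frac{\sum_{x,y\in V}d(x,y)}{\sum_{x,y\in V}\|F(x)-F(y)\|_1}.
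\]
A kernel is \defn{squared Hilbertian} if it has the form $\|v(x)-v(y)\|^2$ for a map $v$ into a Hilbert space. A squared Hilbertian metric is said to have \defn{negative type}.

Arora, Rao, and Vazirani~\cite{ARV} proved that every $n$-point metric of negative type has a non-expansive embedding into the line with average distortion $O(\sqrt{\log n})$. The hypercube shows that this is optimal for the line. However, graph partitioning only needs an embedding into $\ell_1$~\cite{LLR,Rab}, where the hypercube embeds isometrically. Whether the bound is optimal for $\ell_1$ has remained open.

Devanur, Khot, Saket, and Vishnoi~\cite{DKSV} proved a lower bound of $\Omega(\log\log n)$, which Kane and Meka~\cite{KM} raised to $\exp(\Omega(\sqrt{\log\log n}))$. A 2026 preprint of OpenAI~\cite{OAI} obtained $\Omega(\sqrt{\log n}/(\log\log n)^3)$ along a sequence of values of $n$. This left room for a better rounding algorithm, and an improvement of that size does occur in a neighbouring problem. For Euclidean metrics embedded into the line, Spalding-Jamieson~\cite{SJ} recently lowered the classical bound of $O(\sqrt{\log n})$ to the optimal $O(\sqrt{\log n/\log\log n})$. Our main result rules out any such improvement for negative type metrics.

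\begin{theorem}\label{thm:main}
For every $n\ge2$, there is an $n$-point metric $(V,d)$ of negative type such that every non-expansive $F:V\to\ell_1$ has $\avd(F)=\Omega(\sqrt{\log n})$.
\end{theorem}

\subsection{Applications}

\subsubsection{Uniform Sparsest Cut}

Let $G$ be a graph on $n$ vertices with capacities $c_{xy}\ge0$. Its \defn{uniform sparsest cut} value and the \defn{Goemans--Linial relaxation} of this value are
\[
\OPT(G):=\min_{\emptyset\ne S\subsetneq V}\frac{c(S,V\setminus S)}{|S|\,|V\setminus S|},
\qquad
\SDP(G):=\min_{d}\frac{\sum_{\{x,y\}}c_{xy}\,d(x,y)}{\sum_{\{x,y\}}d(x,y)},
\]
where $d$ ranges over nonzero semimetrics of negative type. The \defn{integrality gap} is the supremum of $\OPT(G)/\SDP(G)$ over connected $n$-vertex graphs.

\begin{theorem}\label{thm:gap}
The integrality gap of the Goemans--Linial relaxation for uniform sparsest cut is $\Theta(\sqrt{\log n})$.
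\end{theorem}

For arbitrary demands, the gap was determined to be $\Theta(\sqrt{\log n})$ by Naor and Young~\cite{NY} and Chang, Naor, and Ren~\cite{CNR}. The lower bound there comes from the Heisenberg group, which cannot give an unbounded gap for uniform demands~\cite[Remark~1.1]{CKN}. Theorem~\ref{thm:gap} shows that uniform demands already attain the worst case, up to a constant factor.

\subsubsection{Expander Flows}

Write $\phi(G):=\min_{0<|S|\le n/2}c(S,V\setminus S)/|S|$ for the edge expansion. A weighted graph $H$ on $V$ \defn{routes in} $G$ if its edge weights can be sent as a multicommodity flow within the capacities of $G$. In this case $\phi(G)\ge\lambda_2(H)/2$, where $\lambda_2(H)$ is the second-smallest Laplacian eigenvalue of $H$.

When $H$ is built by the cut-matching game, the optimal spectral guarantee of the game loses a factor $\Theta(\log n/\log\log n)$~\cite{She,SJ}. General expander flows lose only $O(\sqrt{\log n})$~\cite{ARV}. We show that no choice of $H$ does better.

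\begin{theorem}\label{thm:flow}
For every $n\ge2$, there is a connected capacitated graph $G$ on $n$ vertices such that every $H$ that routes in $G$ has $\lambda_2(H)=O\bigl(\phi(G)/\sqrt{\log n}\bigr)$.
\end{theorem}

\subsection{Proof Overview}

We work with spaces assembled from $k$-dimensional boxes, on which distances are Lipschitz and the Gaussian isoperimetric inequality holds with a bounded constant. On such a space, a non-expansive map into $\ell_1$ has average distance $O(k)$. We therefore want a space with constant $k$, average distance $\sqrt m$, and only $e^{O(m)}$ boxes.

We alternate two operations. Taking an $A$-fold \emph{power} multiplies the average distance by $\sqrt A$ and the logarithm of the size by $A$. This is the desired rate, but the dimension is multiplied by $A$ as well. A \emph{reduction} then lowers the dimension again, and changes the average distance and the isoperimetric constant by only a factor $1+O(\eps)$. It acts on one box at a time, so its cost in size is negligible once the number of factors far exceeds the dimension. The values of $\eps$ are summable, so the total loss is a constant.

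Several ideas in the reduction come from~\cite{OAI}. That paper uses many linear charts, most of which are flat in any given direction, and compares smoothed gradients across them. It extends a Hilbert embedding off each chart using auxiliary features of small amplitude, and repairs triangle inequalities with exponential kernels. Our final passage to the uniform measure also follows it. The construction of~\cite{OAI} discretizes an $m$-dimensional cube to precision $1/\mathrm{poly}(m)$. This takes $e^{\Theta(m\log m)}$ points, so removing its other logarithmic losses would still give only $\sqrt{\log n/\log\log n}$. The new ingredients here are the recursion, an invariant that passes to powers without loss, and a reduction that nearly preserves this invariant for an arbitrary input space.

\section{A Dimension Reduction Lemma}

For $r>0$ and $a,b\in[0,\infty]$, let
\[
\psi_r(a):=r(1-e^{-a/r}),\qquad \chi_r(a):=a-\psi_r(a),
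\]
\[
\Delta_r(a,b):=\psi_r(a)+\psi_r(b)-\psi_r(a+b)=\psi_r(a)\psi_r(b)/r.
\]
These functions are nondecreasing in $a$ and $b$, the function $\psi_r$ is concave, and
\begin{equation}\label{eq:psi}
\tfrac12\min\{a,r\}\le\frac{ar}{a+r}\le\psi_r(a)\le\min\{a,r\}.
\end{equation}
The \defn{defect} of a kernel $q$ is $\df_q(x,y,z):=q(x,z)-q(x,y)-q(y,z)$. When $q(x,y)=\|v(x)-v(y)\|^2$, it equals $-2\langle v(x)-v(y),v(z)-v(y)\rangle$. A Hilbert-valued map $v$ on a convex set is \defn{$\Lambda$-smooth} if it is $C^1$, with $\|Dv\|\le\Lambda$ and $\|Dv(x)-Dv(y)\|\le\Lambda\|x-y\|^{1/2}$.

Let $\Phi$ be the standard normal distribution function, and let $I:=\Phi'\circ\Phi^{-1}$, with $I(0)=I(1)=0$. For a bounded function $f$ on a probability space with measure $\mu$, let
\[
\II_\mu(f):=\int_\RR I(\mu(f>t))\,dt.
\]

\begin{definition}\label{def:system}
A $k$-dimensional \defn{system} is a finite disjoint union $Z$ of closed boxes in $\RR^k$, called \defn{cells}, equipped with:
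\begin{itemize}
\item a probability measure $\mu$ that is a positive multiple of Lebesgue measure on each cell;
\item a finite measure $\kappa$ on $Z\times Z$, whose pairs we call \defn{links};
\item a map $v$ from $Z$ to a Hilbert space, with kernel $q(x,y):=\|v(x)-v(y)\|^2$.
\end{itemize}
Write $|x-y|$ for the Euclidean distance within a cell, and set $|x-y|=\infty$ across cells. A \defn{test function} is a real function on $Z$ that is Lipschitz on each cell. Put $\kappa(f):=\int|f(x)-f(y)|\,d\kappa(x,y)$.

The system has \defn{constant} $B$ if every test function satisfies
\begin{equation}\label{eq:iso}
\II_\mu(f)\le B\,\EX|\nabla f|+\kappa(f).
\end{equation}
It has \defn{precision} $(M,R)$, where $R\le1\le M$, if the following hold.
\begin{itemize}
\item[(P1)] Every cell has side lengths in $[1/M,1]$ and measure at least $e^{-M}$.
\item[(P2)] We have $\|v\|\le M$, and $v$ is $M^{1000}$-smooth on each cell.
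\item[(P3)] There is $r\in[M^{-1000},R]$ such that, for all $x,y,z$, with $a=|x-y|$ and $b=|z-y|$,
\[
\df_q(x,y,z)\le\Delta_r(a,b)+R\cdot\one\{a=b=\infty\}.
\]
\item[(P4)] Almost every link has $q(x,y)\le R$, and every test function $g\ge0$ satisfies
\[
\int(g(x)+g(y))\,d\kappa(x,y)\le M\,\EX(g+|\nabla g|).
\]
\end{itemize}
The \defn{average} of $Z$ is $\av(Z):=\EX_{x,y\sim\mu}\,q(x,y)$. Its \defn{size} $N(Z)$ is the number of ordered pairs of cells $(Q,Q')$ with $Q=Q'$ or $\kappa(Q\times Q')>0$.
\end{definition}

Increasing $M$ or $R$ only weakens these conditions. Letting two points approach each other in (P3) gives
\begin{equation}\label{eq:slope}
|\nabla_xq(x,z)|\le\psi_r(|x-z|)/r\le1.
\end{equation}
In particular, $q(\cdot,z)$ is $1$-Lipschitz on each cell.

The next lemma is the main step of the construction.

\begin{lemma}[Reduction]\label{lem:reduce}
There is a universal constant $C_0$ with the following property. Let $0<\eps\le1/C_0$, let $k$ divide $K\ge2$, and assume $k\ge C_0\eps^{-4}\log K$ and $M\ge K^{C_0}$. Let $Z$ be a $K$-dimensional system with constant $B\in[1,M]$, precision $(M,M^{-40})$, and $\av(Z)\ge1$. Then there are $M'\ge M^2$ and a $k$-dimensional system $Z'$, with constant $(1+C_0\eps)B$ and precision $(M',(M')^{-100})$, such that
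\begin{align*}
\av(Z')&\ge(1-C_0\eps)\av(Z),\\
\log M'&\le C_0\,\eps^{-2}\sqrt{K/k}\,\log K\cdot\log M,\\
\log N(Z')&\le\log N(Z)+K^{10}\log M'.
\end{align*}
\end{lemma}

The square root in the second bound is what makes $\log M$ grow more slowly than the number of factors. Powers are handled by the following lemma.

\begin{lemma}[Powers]\label{lem:power}
Let $Z$ be a $k$-dimensional system with constant $B$ and precision $(M,R)$, and let $A\le R^{-2}$ be a positive integer. Then $Z^A$ can be made into an $Ak$-dimensional system with constant $B$, precision $(AM,\sqrt A\,R)$, average $\sqrt A\av(Z)$, and size at most $N(Z)^A$.
\end{lemma}

We also record some consequences of Schoenberg's theory and of Gaussian isoperimetry.

\begin{lemma}\label{lem:kernels}
Let $0<r\le s\le1$.
\begin{itemize}
\item[(a)] The kernels $|x-y|$ and $\chi_r(|x-y|)$ on $\RR^k$ are squared Hilbertian.
\item[(b)] If a kernel $\beta$ is squared Hilbertian on each part of a partition and is $\infty$ across parts, then $\psi_s(\beta)$ is squared Hilbertian, with vectors of norm at most $1$.
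\item[(c)] A map on a box that realizes $\chi_r(|x-y|)$ or $\psi_s(\chi_r(|x-y|))$ is $O(1/r)$-smooth.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:gauss}
The functional $\II$ has the following properties.
\begin{itemize}
\item[(a)] It is a seminorm that vanishes on constants and does not increase under conditional expectation. Also, $\EX_{x,y\sim\mu}|f(x)-f(y)|\le3\,\II_\mu(f)$.
\item[(b)] For the uniform measure on a box with sides at most $s$, we have $\II(f)\le s\,\EX|\nabla f|$.
\item[(c)] If all cells of a system have sides at most $s$ and measure at least $e^{-H}$, with $H\ge1$, then $\II_\mu(f)=O\bigl(\sqrt H\,\EX|f|+s\,\EX|\nabla f|\bigr)$.
\end{itemize}
\end{lemma}

All four lemmas are proved in Appendix~\ref{app}.

\section{Main Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. Let $\eps_j:=2^{-j}$ and $k_j:=2^{5j}$, and fix a sufficiently large universal integer $j_0$.

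\emph{The initial system.}
Let $M_0:=2^{25C_0j_0}$. Take the single cell $[0,1]^{k_{j_0}}$, with no links, and with $q(x,y)=\chi_r(|x-y|)$ for $r=M_0^{-100}$ and $v(0)=0$. Since $\chi_r(a+b)-\chi_r(a)-\chi_r(b)=\Delta_r(a,b)$, condition (P3) holds. By Lemmas~\ref{lem:kernels} and~\ref{lem:gauss}, this system has constant $1$ and precision $(M_0,M_0^{-100})$. Its size is $1$, and its average is at least $\sqrt{k_{j_0}}/6-1\ge2$.

\emph{The recursion.}
Fix $J\ge j_0$. Let $A_j:=2^{20j}$ for $j_0\le j<J$, and let $A_J$ be any power of two in $[32,2^{20J}]$. Put
\[
m_j:=\prod_{i=j_0}^jA_i,\qquad \bar m_j:=\prod_{i=j_0}^j2^{20i}=2^{10j^2+O(j)},\qquad m:=m_J.
\]
Then $m_j\ge2^{-20j}\bar m_j$, and every large number is within a factor $32$ of an attainable value of $m$. We perform two phases.
\begin{enumerate}
\item For $j=j_0,\dots,J$, take the $A_j$-th power, and then reduce the dimension from $A_jk_j$ to $k_{j+1}$ with $\eps=\eps_j$.
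\item For $j=J,\dots,j_0$, reduce the dimension from $k_{j+1}$ to $k_j$ with $\eps=\eps_j$.
\end{enumerate}
We check the hypotheses of Lemma~\ref{lem:reduce}. In a step with index $j$, we have $K\le2^{25j}$ and $k\ge2^{5j}\ge C_0\eps_j^{-4}\log K$. The parameter $M$ is at least squared in each step, so $M\ge2^{25C_0j}\ge K^{C_0}$. An $A_j$-th power turns precision $(M,M^{-100})$ into precision $(M^2,(M^2)^{-40})$. Finally, $\sum_{j\ge j_0}C_0\eps_j$ is small, so the reductions together change the constant and the lower bound on the average by a factor of at most $2$.

The final system $Z$ therefore has dimension $k:=k_{j_0}=O(1)$, constant $2$, and $\av(Z)\ge\sqrt m$. Let $(M,R)$ be its precision, where $R=M^{-100}$.

\emph{The size.}
Step $j$ of the first phase multiplies $\log M$ by at most $2C_0\cdot2^{2j}\cdot2^{10j}\cdot25j\le2^{13j}$. So after this step, $\log M\le\bar m_j^{13/20}\log M_0$. At the end of the first phase,
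\[
\frac{\log N}{m}\le\sum_{j=j_0}^J\frac{2^{250j}\,\bar m_j^{13/20}\log M_0}{m_j}
\le\log M_0\sum_{j\ge j_0}2^{270j}\,\bar m_j^{-7/20}=O(1).
\]
Step $j$ of the second phase multiplies $\log M$ by at most $2^{3j}$. Hence $\log M\le\bar m_J^{4/5}\log M_0$ throughout, and the second phase adds at most $2^{O(J)}\bar m_J^{4/5}=O(m)$ to $\log N$. Thus $M$ and $N(Z)$ are both $e^{O(m)}$.

\emph{A finite metric.}
With $r$ as in (P3), let
\[
d(x,y):=q(x,y)+\psi_r(|x-y|)+R\cdot\one\{|x-y|=\infty\}.
\]
The last two terms have defects at most $-\Delta_r(a,b)$ and $-R\cdot\one\{a=b=\infty\}$, respectively. So $d$ is a metric, and it has negative type by Lemma~\ref{lem:kernels}. Its diameter is $O(M^2)$, and $d(x,y)\le2|x-y|$ by \eqref{eq:slope}.

Divide each side of each cell into $\lceil M\rceil$ equal parts. Let $V_0$ be the set of grid vertices, so that $|V_0|=e^{O(m)}$. For $x\in Z$, let $\hat x$ be a nearest grid vertex in its cell. Then $\EX\,d(\hat x,\hat y)\ge\sqrt m-O(1)$ for independent $x,y\sim\mu$.

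Let $F:V_0\to\ell_1$ be non-expansive, and extend it multilinearly to each grid box. Every partial derivative of $F$ has $\ell_1$ norm at most $2$, so the coordinate functions $F_i$ satisfy $\sum_i|\nabla F_i|\le2k$. Almost every link has $d(x,y)\le3R$, and hence $\|F(x)-F(y)\|_1=O(k/M)$. The total mass of $\kappa$ is at most $M$ by (P4). Summing \eqref{eq:iso} over the coordinates and using Lemma~\ref{lem:gauss}(a), we obtain
\[
\EX\|F(\hat x)-F(\hat y)\|_1\le O(k/M)+3\sum_i\bigl(2\,\EX|\nabla F_i|+\kappa(F_i)\bigr)=O(1).
\]

\emph{The uniform measure.}
Choose an attainable $m=\Theta(\log n)$ with $M^2|V_0|\le n$. Replace each point of $V_0$ by at least one copy, with $n$ copies in total, so that the resulting distribution on $V_0$ is within $O(|V_0|/n)=O(M^{-2})$ of the law of $\hat x$ in total variation. This changes the two averages above by $O(1)$.

Let $V$ be the set of copies. Add $\eta$ to the distance between any two distinct copies, where $0<\eta\le1$ is at most the minimum distance in $V_0$. The result is an $n$-point metric of negative type with average distance $\Omega(\sqrt m)$. A non-expansive map on $V$ is $2$-Lipschitz for $d$ on a set of representatives, and it sends each copy to within distance $1$ of the image of its representative. So its average distance is $O(1)$, and its average distortion is $\Omega(\sqrt{\log n})$.
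\end{proof}

\section{Uniform Sparsest Cut}

We use the usual duality between average distortion and sparsest cut~\cite{LLR,Rab}. In this section and the next, sums run over unordered pairs.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The upper bound is the theorem of~\cite{ARV}. For the lower bound, take $(V,d)$ from Theorem~\ref{thm:main}, and consider the linear program
\[
\max\Bigl\{\sum_Sz_S\,|S|\,|V\setminus S|\ :\ z\ge0,\ \ \sum_Sz_S\,|\one_S(x)-\one_S(y)|\le d(x,y)\text{ for all }x,y\Bigr\}.
\]
A feasible $z$ gives the non-expansive map $x\mapsto(z_S\one_S(x))_S$. So the optimum is at most $O(1/\sqrt{\log n})\sum d(x,y)$. An optimal dual solution consists of capacities $c\ge0$ such that $c(S,V\setminus S)\ge|S|\,|V\setminus S|$ for all $S$, and $\sum c_{xy}d(x,y)$ equals this optimum. The corresponding graph has $\OPT(G)\ge1$ and $\SDP(G)=O(1/\sqrt{\log n})$.
\end{proof}

\section{Expander Flows}

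\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Take $G$ and $d$ from the preceding proof, so that $\phi(G)\ge n/2$. Suppose $H$ has weights $h_{xy}$ and routes in $G$. The triangle inequality along the flow paths gives $\sum h_{xy}d(x,y)\le\sum c_{xy}d(x,y)$. Applying the Rayleigh quotient bound to the coordinates of vectors realizing $d$, we get
\[
\lambda_2(H)\le n\,\frac{\sum h_{xy}d(x,y)}{\sum d(x,y)}=O\Bigl(\frac n{\sqrt{\log n}}\Bigr)=O\Bigl(\frac{\phi(G)}{\sqrt{\log n}}\Bigr).\qedhere
\]
\end{proof}

\appendix

\section{Lemma Proofs}\label{app}

\subsection{Kernels, Isoperimetry, and Powers}

\begin{proof}[Proof of Lemma~\ref{lem:kernels}]
Let $\beta$ be squared Hilbertian. By Schoenberg's theorem~\cite{Sch}, the kernel $e^{-\beta/s}$ is positive semidefinite, and $g(\beta)$ is squared Hilbertian whenever $g$ is continuous, $g(0)=0$, and $g'$ is completely monotone. For (a), use $g(z)=\sqrt z$ and $g(z)=\chi_r(\sqrt z)$. The latter has the completely monotone derivative $\frac1{2r}\int_0^1e^{-\theta\sqrt z/r}d\theta$. For (b), use the block diagonal Gram kernel $\frac s2e^{-\beta/s}$.

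In (c), the kernel has the form $g(x-y)$, where $g$ is $C^2$ and its Hessian is $O(1/r)$-bounded and $O(1/r^2)$-Lipschitz. Inner products of increments of $v$ are second differences of $g$. Hence the difference quotients of $v$ converge, and $\langle Dv(x)u,Dv(y)u\rangle=\frac12\partial_u^2g(x-y)$. For unit $u$, this gives $\|Dv(x)u\|^2=O(1/r)$ and
\[
\|Dv(x)u-Dv(y)u\|^2=\partial_u^2g(0)-\partial_u^2g(x-y)=O(|x-y|/r^2).\qedhere
\]
\end{proof}

The Gaussian isoperimetric inequality~\cite{Bor,ST} states that a set of standard Gaussian measure $p$ has Gaussian perimeter at least $I(p)$.

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
For a standard normal $\gamma$ and an event $S$, we have $\EX[\gamma\one_S]\le I(\Pr S)$, with equality when $S$ is an upper level set of $\gamma$. So $\II(f)$ is the maximum of $\EX[\gamma f]$ over all couplings of $\mu$ with $\gamma$. This shows that $\II$ is a seminorm vanishing on constants. For conditional expectations, make $\gamma$ conditionally independent of $f$. The last claim of (a) follows from $2p(1-p)\le3I(p)$.

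The uniform measure in (b) is an $s$-Lipschitz image of Gaussian measure. So (b) follows from isoperimetry and the coarea formula.

For (c), subadditivity lets us assume that $f\ge0$ is supported on one cell, of measure $p$. We have $I(u)=O(u\sqrt{\log(e/u)})$ on $(0,1]$, with a matching lower bound on $(0,\frac12]$. Thus $I(pu)=O(pu\sqrt H+pI(u))$ for $u\in[0,1]$. Take $u$ to be the relative measure of $\{f>t\}$ in the cell, integrate over $t\ge0$, and apply (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:power}]
Give $Z^A$ the product cells, the product measure, and the map $A^{-1/4}\bigoplus_iv(x_i)$. Its link measure is a sum of $A$ terms. In the $i$th term, the two $i$th coordinates are drawn from $\kappa$, and each other coordinate is drawn from $\mu$ and shared by both endpoints. The claims on the average and size, and (P1), (P2), and (P4), follow directly.

For (P3), let $a_i,b_i$ be the distances in the factors, so that $a^2=\sum a_i^2$ and $b^2=\sum b_i^2$. The function $z\mapsto\psi_r(\sqrt z)^2$ is concave, because $\psi_r'(a)\psi_r(a)/a$ is decreasing. By Cauchy--Schwarz and Jensen,
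\[
\frac1{\sqrt A}\sum_i\Delta_r(a_i,b_i)\le\frac{\sqrt A}r\,\psi_r\Bigl(\frac a{\sqrt A}\Bigr)\psi_r\Bigl(\frac b{\sqrt A}\Bigr)=\Delta_{r\sqrt A}(a,b).
\]
The remaining terms sum to at most $\sqrt A\,R$, and they vanish unless $a=b=\infty$.

It remains to prove \eqref{eq:iso} for the product. Without links, this is the tensorization argument of Bobkov~\cite{Bob} and Barthe and Maurey~\cite{BM}, which we adapt. We claim that \eqref{eq:iso} is equivalent to
\begin{equation}\label{eq:bobkov}
I(\EX f)\le\EX\sqrt{I(f)^2+B^2|\nabla f|^2}+\kappa(f)\qquad\text{for all test functions }f:Z\to[0,1].
\end{equation}
To deduce \eqref{eq:iso}, apply \eqref{eq:bobkov} to $f_t:=\min\{1,(f-t)_+/\delta\}$ and integrate over $t$. This gives $\int I(\EX f_t)\,dt\le\delta+B\,\EX|\nabla f|+\kappa(f)$. Now let $\delta\to0$.

Conversely, assume \eqref{eq:iso}. Let $\lambda_0$ be the law of $f:Z\to[0,1]$, and let $U(t):=\mu(f>t)$. The set $\{(p,t)\in(0,1)^2:p<U(t)\}$ has area $\EX f$. Its image under $(\Phi^{-1},\Phi^{-1})$ is bounded by a monotone curve, with Gaussian length element $\sqrt{I(t)^2dp^2+I(p)^2dt^2}$. Isoperimetry in the plane therefore gives
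\[
I(\EX f)\le\bigl\|\bigl(I(t)\,d\lambda_0(t),\ I(U(t))\,dt\bigr)\bigr\|,
\]
where the right side is the Euclidean total variation of an $\RR^2$-valued measure on $[0,1]$. Applying \eqref{eq:iso} to all nondecreasing $C^1$ functions of $f$ shows that $I(U(t))\,dt\le\lambda_1+\lambda_2$ as measures. Here $\lambda_1$ is the image of $B|\nabla f|\,d\mu$ under $f$, and $\lambda_2$ is the $\kappa$-integral of Lebesgue measure on the interval between $f(x)$ and $f(y)$. The mass of $\lambda_2$ is $\kappa(f)$. Also, $\|(I\,d\lambda_0,d\lambda_1)\|\le\EX\sqrt{I(f)^2+B^2|\nabla f|^2}$, since taking images does not increase total variation. This proves \eqref{eq:bobkov}.

Finally, suppose \eqref{eq:bobkov} holds on two systems, and let $f$ be defined on their product. Apply \eqref{eq:bobkov} to $f_1(x_1):=\EX_{x_2}f(x_1,x_2)$, and then bound $I(f_1(x_1))$ by applying it to $f(x_1,\cdot)$. The inner link term leaves the square root by the triangle inequality. Minkowski's inequality then gives \eqref{eq:bobkov} on the product. Induction on $A$ completes the proof.
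\end{proof}

The rest of the appendix proves Lemma~\ref{lem:reduce}. Implied constants do not depend on $C_0$, which is chosen last. The hypotheses imply that $K$ is large, that $\eps^{-4}\le K$, and that $M$ exceeds each fixed polynomial in $K$ that occurs. We write $R:=M^{-40}$ and take $r$ from (P3).

\subsection{Linear Charts}

Let $A:=K/k$ and $T:=AK^8$. Let $E:=(\RR^k)^T$, with the norm $\|y\|_E:=\sum_{i=1}^T|y_i|$. Inner products and adjoints are the standard Euclidean ones. Part (c) below is a polynomial form of a Kashin representation, obtained by truncation as in~\cite{LV}.

\begin{lemma}\label{lem:frames}
For $\alpha\in[K^8]$, there are linear maps $G_\alpha:\RR^K\to E$ and $\Pi_\alpha:E\to\RR^K$, and polynomial maps $h_\alpha:\RR^K\to E$ of degree at most $D=O(\eps^{-2}\sqrt A\log K)$, with these properties.
\begin{itemize}
\item[(a)] $\Pi_\alpha G_\alpha=\mathrm{Id}$, $\|\Pi_\alpha\|\le\sqrt A$, and $|u|/(1+3\eps)\le\|G_\alpha u\|_E\le|u|$.
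\item[(b)] For each unit vector $u$, all but an $\eps$ fraction of the indices $\alpha$ are \defn{good for $u$}, meaning that $|(G_\alpha u)_i|\le(1+\eps)/T$ for every $i$.
\item[(c)] $h_\alpha(0)=0$ and $G_\alpha^*h_\alpha(u)=u$. If $|u|\le1$, then $|h_\alpha(u)_i|\le|u|+3\eps$ for every $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a family of at most $K^9$ linear maps $P:\RR^K\to\RR^k$ with $PP^*=A\cdot\mathrm{Id}$. We claim that there are $K^8$ orthogonal matrices $O$ such that, for each unit $u$, all but a $K^{-3}$ fraction of them satisfy $\max_P|POu|^2\le1+\eps^2$.

Choose the matrices independently from Haar measure. For fixed $u$, concentration on the sphere gives
\[
\Pr\bigl(\max_P|POu|>1+\eps^2/6\bigr)\le K^9e^{-\Omega(\eps^4k)}\le K^{-3}/2.
\]
By Hoeffding's inequality, more than a $K^{-3}$ fraction of the matrices fail with probability at most $e^{-K^2/2}$. Take a union bound over a $K^{-2}$-net of the sphere, of size at most $(3K^2)^K$. Moving to a net point changes $|POu|$ by at most $\sqrt AK^{-2}\le\eps^2/6$. This proves the claim.

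Apply the claim to the $A$ projections onto consecutive blocks of $k$ coordinates, each scaled by $\sqrt A$. The compositions are $T$ maps $P_i$ with $\frac1T\sum_iP_i^*P_i=\mathrm{Id}$. For each unit $u$, all but a $K^{-3}$ fraction of them have $|P_iu|^2\le1+\eps^2$. Apply the claim again to these maps, obtaining matrices $O_\alpha$. Fix $\alpha$, write $P_i$ for $P_iO_\alpha$, and set
\[
G_\alpha u:=\tfrac1T(P_iu)_{i\le T},\qquad\Pi_\alpha y:=\sum_iP_i^*y_i.
\]
This gives (b), and all of (a) except the lower bound.

Next we find a polynomial $p$ of degree $O(\eps^{-2}\sqrt A\log K)$ that maps $[-1,A]$ into $[0,1]$, with $p\ge1-K^{-3}$ on $[-1,\eps^2]$ and $p\le K^{-3}$ on $[2\eps^2,A]$. Take the piecewise linear function of $z$ that drops from $1$ to $0$ on $[\eps^2,2\eps^2]$. Under the substitution $z=-1+(A+1)\sin^2(\theta/2)$, it is $O(\eps^{-2}\sqrt A)$-Lipschitz in $\theta$. Jackson's theorem says that convolution with a suitable nonnegative even trigonometric polynomial of degree $l$ approximates an $L$-Lipschitz function within $O(L/l)$. This yields a $[0,1]$-valued polynomial in $z$ of degree $O(\eps^{-2}\sqrt A)$ with error at most $1/4$. Compose it with $\theta\mapsto\Pr(\mathrm{Bin}(l',\theta)>l'/2)$, where $l'=O(\log K)$, to obtain $p$.

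Now define
\[
h^0(u)_i:=p(|P_iu|^2-|u|^2)\,P_iu,\qquad e(u):=u-G_\alpha^*h^0(u),\qquad h_\alpha(u)_i:=h^0(u)_i+P_ie(u).
\]
Then $h_\alpha(0)=0$ and $G_\alpha^*h_\alpha(u)=u$. For $|u|\le1$, we have $|h^0(u)_i|\le|u|+2\eps$. The average of $1-p(|P_iu|^2-|u|^2)$ over $i$ is at most $2K^{-3}$. Hence $|e(u)|\le2AK^{-3}$ and $|P_ie(u)|\le\eps$, which proves (c). Finally, for unit $u$ we have $1=\langle h_\alpha(u),G_\alpha u\rangle\le(1+3\eps)\|G_\alpha u\|_E$.
\end{proof}

\subsection{Extending the Hilbert Map}

The next lemma chooses an integer $\Gamma\ge M^{2000}$. In terms of it, our scales are
\[
t:=\Gamma^{-3},\qquad\sigma:=\Gamma^{-6},\qquad\tau:=\Gamma^{-7},\qquad M':=\Gamma^8,\qquad r':=(M')^{-102}.
\]
Translate each cell $Q$ of $Z$ so that it is centered at the origin. Let $\Xi:=[-\sigma/2,\sigma/2]^{kT}\subset E$. The \defn{charts} are the convex sets $Y_{Q,\alpha}:=G_\alpha Q+\Xi$. Let $Y$ be their disjoint union, with distance $\infty$ across charts. A point $y\in Y_{Q,\alpha}$ \defn{lies over} $x\in Q$ if $\|y-G_\alpha x\|_E\le M\sigma$.

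\begin{lemma}\label{lem:extend}
For some $\Gamma=M^{O(D)}$, there is a Hilbert-valued map $w$ on $Y$, with $\|w\|\le2M$, that is $\Gamma$-smooth on each chart and whose kernel $q_w$ has these properties.
\begin{itemize}
\item[(a)] If $y,y'$ lie over $x,x'$, then $|q_w(y,y')-q(x,x')|\le2\sqrt K\,R$.
\item[(b)] With $a=\|y_1-y_0\|_E$ and $b=\|y_2-y_0\|_E$,
\[
\df_{q_w}(y_1,y_0,y_2)\le(1+10\eps)\Delta_r(a,b)+16\eps\,\Delta_t(a,b)+R\cdot\one\{a=b=\infty\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Within this proof, replace $v(x)$ by $v((1-R)x)$. By \eqref{eq:slope}, this changes $q$ by at most $\sqrt K\,R$. The new map is defined on the enlarged cells $Q/(1-R)$, which contain the $R/(2M)$-neighbourhoods of the original cells. It satisfies (P2), (P3), and \eqref{eq:slope} there. Put
\[
u(x,z):=\nabla_xq(x,z)=2Dv(x)^*(v(x)-v(z)),\qquad\Theta(z):=\bigoplus_{l=0}^Dv(z)^{\otimes l}.
\]
The vector $u(x,z)$ is affine in $v(z)$. Expanding $h_\alpha$ into monomials therefore gives linear maps $W_\alpha(x)$ on $E$, polynomial in $v(x)$ and $Dv(x)$, such that
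\begin{equation}\label{eq:W}
\langle W_\alpha(x)\xi,\Theta(z)\rangle=\langle\xi,h_\alpha(u(x,z))\rangle\qquad\text{for all }\xi\in E\text{ and all }z.
\end{equation}
A polynomial of degree $D$ in $K$ variables that is bounded by $2$ on the unit ball has coefficients of total absolute value $K^{O(D)}$. So there is an integer $\Gamma_0=M^{O(D)}$, at least $M^{2000}$, that bounds the norms and the $\frac12$-H\"older constants of $\Theta$, $D\Theta$, and $W_\alpha$ on each cell.

Mollify $W_\alpha$ at scale $\Gamma_0^{-6}$ to obtain $\widetilde W_\alpha$. On the $\Gamma_0^{-1}$-neighbourhood of $Q$, it is within $\Gamma_0^{-2}$ of $W_\alpha$, and its first two derivatives are at most $\Gamma_0^{14}$. Set $\delta:=\Gamma_0^{-2}$ and $\Gamma:=\Gamma_0^{100}$. For $y\in Y_{Q,\alpha}$, let $x:=\Pi_\alpha y$. This point is within $M\sigma$ of $Q$, and $\|y-G_\alpha x\|_E\le M\sigma$. Define
\[
w(y):=v(x)\oplus\Bigl(\delta\,\Theta(x)-\frac1{2\delta}\widetilde W_\alpha(x)(y-G_\alpha x)\Bigr).
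\]
This map is $\Gamma$-smooth. Its last term has norm at most $\Gamma\sigma$, and $\|\delta\Theta\|\le\Gamma_0^{-1}$. Together with \eqref{eq:slope}, these bounds give $\|w\|\le2M$ and (a).

For (b), assume $a\le b$ by symmetry. Let $x_j$ be the image of $y_j$ under the map $\Pi_\alpha$ of its chart. By Lemma~\ref{lem:frames}(a),
\begin{equation}\label{eq:compare}
|x_j-x_0|\le(1+4\eps)\|y_j-y_0\|_E\qquad\text{whenever }\|y_j-y_0\|_E\ge t.
\end{equation}
We distinguish three cases, using \eqref{eq:psi} in each.

\emph{Case 1: $b\le t$.} The defect is at most $2\Gamma^2ab\le\eps ab/(4t)\le\eps\Delta_t(a,b)$.

\emph{Case 2: $a\ge t$.} Deleting the last term of $w$ changes the defect by $O(M\Gamma\sigma)\le\eps t/4\le\eps\Delta_t(a,b)$. The map $\delta\Theta$ contributes at most
\[
8\Gamma_0^{-2}\min\{1,|x_1-x_0|\}\min\{1,|x_2-x_0|\}\le\eps\Delta_r(|x_1-x_0|,|x_2-x_0|).
\]
Now apply (P3) to $v$, and use \eqref{eq:compare}, the concavity of $\psi_r$, and $(1+\eps)(1+4\eps)^2\le1+10\eps$.

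\emph{Case 3: $a\le t\le b$.} Let $\alpha$ be the index of the chart containing $y_0$ and $y_1$. Put $e:=y_1-y_0$ and $u:=u(x_0,x_2)$. Expanding $w$ to first order at $y_0$ gives
\[
\df_{q_w}(y_1,y_0,y_2)\le\langle\Pi_\alpha e,u\rangle+\bigl\langle W_\alpha(x_0)(e-G_\alpha\Pi_\alpha e),\ \Theta(x_2)-\Theta(x_0)\bigr\rangle+\eps a.
\]
Here $\eps a$ absorbs four errors:
\begin{itemize}
\item $O(M\Gamma a^{3/2})$ from the Taylor remainder;
\item $O(\sqrt A\,\Gamma_0^{-2}a)$ from the derivative of $\delta\Theta$;
\item $O(\sqrt A\,\Gamma_0^{-1}a)$ from replacing $\widetilde W_\alpha$ by $W_\alpha$;
\item $O(\Gamma^2\sigma a)$ from the terms containing the offset of $y_0$ or $y_2$ from its chart subspace.
\end{itemize}
By \eqref{eq:W}, and since $h_\alpha(u(x_0,x_0))=h_\alpha(0)=0$, the second inner product equals
\[
\langle e-G_\alpha\Pi_\alpha e,h_\alpha(u)\rangle=\langle e,h_\alpha(u)\rangle-\langle\Pi_\alpha e,u\rangle.
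\]
So the defect is at most $\langle e,h_\alpha(u)\rangle+\eps a\le a(|u|+4\eps)$. By \eqref{eq:slope} and \eqref{eq:compare}, we have $|u|\le(1+4\eps)\psi_r(b)/r$. Since $a\le(1+\eps)\psi_r(a)$ and $a\le4\Delta_t(a,b)$, the claim follows.
\end{proof}

\subsection{The Main Cells}

Sample $x\sim\mu$, and let $Q$ be its cell. Independently sample $\alpha\in[K^8]$, $i\in[T]$, and $\xi\in\Xi$ uniformly, and put $y:=G_\alpha x+\xi\in Y_{Q,\alpha}$. Divide each side of $Q$ and of $\Xi$ into $1/\tau$ equal parts. Let $\hat x$ and $\hat\xi$ be the centers of the small boxes containing $x$ and $\xi$, with ties broken by a fixed rule.

For each value of $(Q,\alpha,i,\hat x,(\hat\xi_l)_{l\ne i})$, create a \defn{main cell} $[-\sigma/2,\sigma/2]^k$. Let $X$ be the point $\xi_i$ of the sampled main cell. Thus $X$ retains one block of $\xi$ exactly and rounds everything else. Let $Z_1$ be the union of the main cells, and let $\mu_1$ be the law of $X$. A \defn{lift} of $x\in Z$ is a sample of $X$ given $x$. The position of $X$ in its chart is
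\[
\iota(X):=G_\alpha\hat x+(\hat\xi_1,\dots,\hat\xi_{i-1},\xi_i,\hat\xi_{i+1},\dots,\hat\xi_T)\in Y_{Q,\alpha}.
\]
It lies over $x$, and $\|\iota(X)-y\|_E\le M\tau$. On each main cell, $\iota$ is an isometry.

Let $\beta(y,y'):=\sum_i\chi_{r'}(|y_i-y_i'|)$ within a chart, and let $\beta:=\infty$ across charts. With $\lambda:=(1+\eps)(1+26\eps)$, let $q_1$ be the pullback under $\iota$ of
\[
\frac1\lambda\Bigl(q_w+(1+10\eps)\psi_r(\beta)+16\eps\,\psi_t(\beta)+R\cdot\one\{\beta=\infty\}\Bigr).
\]
By Lemma~\ref{lem:kernels}, the kernel $q_1$ is realized by a map $v_1$ with $\|v_1\|\le3M$ that is $O(1/r')$-smooth on each main cell. By Lemma~\ref{lem:extend},
\begin{equation}\label{eq:dist}
\begin{aligned}
|\lambda q_1(X,X')-q(x,x')|&\le KR&&\text{if $X,X'$ are lifts of $x,x'$},\\
q_1(X,X')&\le2\|\iota(X)-\iota(X')\|_E&&\text{if this norm is at most $t$}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:maincells}
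The kernel $q_1$ satisfies the inequality in (P3), with $r'$ and $2Tr'$ in place of $r$ and $R$.
\end{lemma}

\begin{proof}
Consider a triple $X_1,X_0,X_2$ with positions $y_1,y_0,y_2$, and let $a,b$ be as in Lemma~\ref{lem:extend}(b). The indicator term of $q_1$ cancels the indicator term in that lemma. The other two coefficients sum to $1+26\eps$. It therefore suffices to show, for $s\in\{r,t\}$, that
\[
\Lambda_s:=\Delta_s(a,b)+\df_{\psi_s(\beta)}(y_1,y_0,y_2)
\]
is always at most $2Tr'$, and is at most $(1+\eps)\Delta_{r'}(a,b)$ when $X_0$ and $X_1$ share a cell. Here we use symmetry in $X_1,X_2$, and the fact that $\iota$ does not increase distances.

Put $\bar a:=\beta(y_1,y_0)$ and $\bar b:=\beta(y_2,y_0)$. Within a chart, $\beta$ lies between the distance minus $Tr'$ and the distance. So
\[
\Lambda_s\le\psi_s(a)-\psi_s(\bar a)+\psi_s(b)-\psi_s(\bar b)\le2Tr'.
\]

Now let $X_0$ and $X_1$ share a cell. Then $y_0$ and $y_1$ differ in one block, $a\le\sigma\sqrt k$, and $a-\bar a=\psi_{r'}(a)$. If $b=\infty$, the same display gives $\Lambda_s\le\psi_{r'}(a)=\Delta_{r'}(a,b)$. Otherwise, write $\Delta':=\Delta_{r'}(a,b)$. Since only one block differs, $\beta(y_1,y_2)\le\bar a+\bar b+\Delta'$. Also, $b-\bar b\le T\psi_{r'}(b)$. By concavity and the product formula for $\Delta_s$,
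\begin{align*}
\Lambda_s&\le\Delta_s(a,b)-\Delta_s(\bar a,\bar b)+e^{-\bar b/s}\Delta'\\
&\le\psi_{r'}(a)(1-e^{-\bar b/s})+Ta\,\psi_{r'}(b)/s+e^{-\bar b/s}\Delta'\\
&=\Delta'+\psi_{r'}(a)\,e^{-b/r'}(1-e^{-\bar b/s})+Ta\,\psi_{r'}(b)/s\\
&\le\Delta'+(T+1)\,a\,\psi_{r'}(b)/s&&\text{since }be^{-b/r'}\le\psi_{r'}(b)\\
&\le\bigl(1+(T+1)(a+r')/s\bigr)\Delta'&&\text{by \eqref{eq:psi}}.
\end{align*}
The last factor is at most $1+\eps$, because $s\ge t$ and $\sigma=t^2$.
\end{proof}

\subsection{Transferring the Isoperimetric Inequality}

A box of dimension at most $K^9$, with sides at least $s$, carries a smooth function $\varphi$ of mean $1$ supported in its interior, with $0\le\varphi\le1+\eps$ and $|\nabla\varphi|\le M/s$. A product of one-dimensional cutoffs has these properties. Fix such functions $\varphi_Q$ and $\varphi_\Xi$.

Let $\rho:=M^{-20}$. For $x\in Q$, let $x^*:=(1-\rho)x+\rho\zeta$, where $\zeta\in Q$ has density $\varphi_Q$ relative to the uniform measure. Write $\mathcal Sg(x):=\EX g(x^*)$, and write $\mathcal Ug(x)$ for the same average with $\zeta$ uniform. For bounded measurable $g$,
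\begin{equation}\label{eq:smooth}
\EX\,\mathcal S|g|,\ \EX\,\mathcal U|g|\le(1+\eps)\EX|g|,\qquad|\nabla\mathcal Sg|\le M^2\rho^{-1}\,\mathcal U|g|.
\end{equation}
The first bound holds because $(1-\rho)^{-K}\le1+\eps$, and the second follows by differentiating $\varphi_Q$.

We define four measures on $Z_1\times Z_1$, each with an associated length. Lifts are taken independently.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|l}
$l$&measure $\kappa_l$&length $\ell_l$\\\hline
1&$M^4\sigma^{-1}$ times the law of two independent copies of $X$ given $y\in Y$&$M^2\tau$\\
2&$M^5\rho^{-1}$ times the law of two lifts of $x\sim\mu$&$MR$\\
3&$M^2$ times the law of a lift of $x\sim\mu$ and a lift of $x^*$&$M\rho$\\
4&$\kappa$, with each link $(x,z)$ replaced by lifts of $x^*$ and $z^*$&$M\rho$
\end{tabular}
\end{center}
By \eqref{eq:dist} and \eqref{eq:slope}, we have $q_1\le\ell_l/2$ almost everywhere for $\kappa_l$. For a test function $f$ on $Z_1$, put
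\[
\bar f(x):=\EX[f(X)\mid x],\qquad\tilde f:=\mathcal S\bar f,\qquad\En(f):=B\,\EX_{\mu_1}|\nabla f|+\sum_l\kappa_l(f).
\]
Also write $[g]_l:=\int(g(X)+g(X'))\,d\kappa_l(X,X')$.

\begin{lemma}\label{lem:transfer}
For test functions $f$ and $g\ge0$ on $Z_1$,
\begin{align}
\II_\mu(\tilde f)&\le(1+O(\eps))\,\En(f),&\EX|f(X)-\tilde f(x)|&\le M^{-2}\En(f),\label{eq:transfer}\\
\sum_l[g]_l&=O(M^4\sigma^{-1})\,\EX_{\mu_1}g,&\sum_l\ell_l[g]_l&=O(M^{-14})\bigl(\EX_{\mu_1}g+\En(g)\bigr).\label{eq:marginals}
\end{align}
\end{lemma}

\begin{proof}
Let $F(y)$ be a bounded measurable version of $\EX[f(X)\mid y]$. By Jensen's inequality,
\[
e_1:=\EX|f(X)-F(y)|\le\sigma M^{-4}\kappa_1(f),\qquad e_2:=\EX|f(X)-\bar f(x)|\le\rho M^{-5}\kappa_2(f).
\]
Define $g_\alpha(x):=\EX_\xi[F(G_\alpha x+\xi)\varphi_\Xi(\xi)]$. Then $\EX_{x,\alpha}|\bar f-g_\alpha|\le2(e_1+e_2)$. For a unit vector $u$,
\[
\partial_ug_\alpha(x)=-\sum_i\EX_\xi\bigl[F(G_\alpha x+\xi)\,\langle(G_\alpha u)_i,\nabla_{\xi_i}\varphi_\Xi(\xi)\rangle\bigr].
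\]
In the $i$th term, replace $F(G_\alpha x+\xi)$ by $f(X)$, where $X$ is the point determined by $(x,\alpha,i,\xi)$. The cell of $X$ does not depend on $\xi_i$, so we may integrate by parts in $\xi_i$. If $\alpha$ is good for $u$, we obtain, at every $x$,
\[
|\partial_ug_\alpha(x)|\le\Psi_\alpha(x):=\EX\Bigl[(1+\eps)^2|\nabla f(X)|+2M\sigma^{-1}|f(X)-F(y)|\ \Bigm|\ x,\alpha\Bigr].
\]
Fix $x$, and take $u$ in the direction of $\nabla\tilde f(x)$. For each $\alpha$ good for $u$, the bound \eqref{eq:smooth} gives
\[
|\nabla\tilde f(x)|=\partial_u\mathcal Sg_\alpha(x)+\partial_u\mathcal S(\bar f-g_\alpha)(x)\le\mathcal S\Psi_\alpha(x)+M^2\rho^{-1}\,\mathcal U|\bar f-g_\alpha|(x).
\]
The right side is nonnegative for every $\alpha$, and at least a $1-\eps$ fraction of the indices are good. Averaging over $\alpha$ and then over $x$ yields
\begin{equation}\label{eq:gradient}
\EX|\nabla\tilde f|\le(1+O(\eps))\,\EX_{\mu_1}|\nabla f|+M^{-2}\bigl(\kappa_1(f)+\kappa_2(f)\bigr).
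\end{equation}
Since $\kappa(\tilde f)\le\kappa_4(f)$ and $B\le M$, applying \eqref{eq:iso} to $\tilde f$ proves the first bound of \eqref{eq:transfer}. The second is Jensen's inequality for $\kappa_3$.

For $l\le3$, both marginals of $\kappa_l$ are $\mu_1$ times the weight in the table. Each weight is at most $M^4\sigma^{-1}$, and its product with $\ell_l$ is at most $M^{-14}$. For $l=4$, condition (P4) gives $[g]_4\le M\,\EX(\tilde g+|\nabla\tilde g|)$. By \eqref{eq:smooth} and \eqref{eq:gradient},
\[
\EX\tilde g\le2\,\EX_{\mu_1}g,\qquad\EX|\nabla\tilde g|\le2\min\bigl\{M^2\rho^{-1}\EX_{\mu_1}g,\ \En(g)\bigr\}.
\]
This proves \eqref{eq:marginals}.
\end{proof}

\subsection{Completing the Reduction}

The pairs of the measures $\kappa_l$ are too far apart to serve as links of $Z'$. We bridge them with additional cells.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Divide each main cell into at most $(r')^{-k}$ congruent cubes of diameter at most $r'$, called \defn{patches}. Each cell of $Z$ gives rise to the same number $J$ of patches, all of equal measure. Since $kT=K^9$, we have
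\[
\log J=O(K^9\log M')\le M.
\]
So the smallest measure $p$ of a patch is at least $e^{-2M}$.

For each $l$ and each ordered pair of patches with $\kappa_l(P\times P')>0$, add to $\kappa_l$ the uniform measure of mass $p^2$ on $P\times P'$. There are at most $1/p$ patches, so each marginal increases by at most $\mu_1$. Since $\En$ only increases, Lemma~\ref{lem:transfer} remains valid.

\emph{Cells, measure, and links.}
For each triple $e=(l,P,P')$ with $m_e:=\kappa_l(P\times P')>0$, create a cell $[0,L_e]^k$, called a \defn{wire}, where $L_e:=100\ell_l$. Its two \defn{ends} are the facets on which the first coordinate is $0$ and $L_e$. Let $\nu$ give uniform mass $m_eL_e$ to each wire. Taking $g=1$ in \eqref{eq:marginals} shows that the total mass $|\nu|$ is $O(M^{-14})$.

Let $Z'$ consist of the main cells and the wires, with $\mu':=(\mu_1+\nu)/(1+|\nu|)$. Replace each pair $(X,X')\in P\times P'$ of $\kappa_l$ by two pairs. One joins $X$ to a uniform point of the first end of the wire $(l,P,P')$, and the other joins $X'$ to a uniform point of its second end. Let $\kappa^\circ$ be the resulting measure, summed over $l$, and set $\kappa':=2\kappa^\circ$.

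There are at most $4N(Z)J^2$ wires, so $N(Z')\le13N(Z)J^2$. This gives the size bound. The bound on $M'$ follows from $\log M'=O(D\log M)$. Every cell has measure at least $p^2\tau/2\ge e^{-M^2}$ and sides in $[\tau,100M\rho]$, which gives (P1).

The average of $g\ge0$ over an end of a wire is at most the average of $g+L_e|\nabla g|$ over the wire. Together with \eqref{eq:marginals}, this gives the integral inequality of (P4) with constant $O(M^4\sigma^{-1}+\tau^{-1})\le M'$.

\emph{The isoperimetric inequality.}
Let $f$ be a test function on $Z'$. Define $\tilde f$ and $\En(f)$ from its restriction to $Z_1$, and add a constant so that $\EX\tilde f=0$. Integrating along the wires gives
\[
\En(f)\le\En'(f):=B\int|\nabla f|\,d(\mu_1+\nu)+\kappa^\circ(f).
\]
By \eqref{eq:transfer} and Lemma~\ref{lem:gauss}(a), we have $\EX_{\mu_1}|f|=O(\En(f))$. Compare the values of $f$ on a wire with its values on the first end, and then with its values on the patch linked to that end. Using \eqref{eq:marginals} and $\En(|f|)\le\En(f)$, we get
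\[
\int|f|\,d\nu\le100\sum_l\ell_l\,[\,|f|\,]_l+100M\rho\,\En'(f)=O(M^{-14})\,\En'(f).
\]
Let $g:=\EX[\tilde f(x)\mid X]$ on the main cells, and let $g:=0$ on the wires. This function is constant on each cell, because the coordinate $\xi_i$ of $X$ is independent of the pair formed by $x$ and the cell of $X$. By \eqref{eq:transfer} and the last display, $\EX_{\mu'}|f-g|=O(M^{-2})\En'(f)$.

We can sample $\mu'$ by replacing $X$ with an independent wire point with probability $|\nu|/(1+|\nu|)$. Under this coupling, $g$ is a conditional expectation of $\tilde f(x)$. Parts (a) and (c) of Lemma~\ref{lem:gauss}, with $H=M^2$, now give
\[
\II_{\mu'}(f)\le\II_{\mu'}(g)+\II_{\mu'}(f-g)\le\II_\mu(\tilde f)+O(1/M)\,\En'(f)\le(1+O(\eps))\,\En'(f).
\]
The right side is at most $(1+O(\eps))B\,\EX_{\mu'}|\nabla f|+\kappa'(f)$, as required.

\emph{The Hilbert map.}
On the main cells, let $v':=v_1$. Put $R_1:=3Tr'$, which bounds every defect of $q_1$ by Lemma~\ref{lem:maincells}. Consider a wire $e=(l,P,P')$, and let $X_0,X_1$ be the centers of $P,P'$. Take two orthonormal vectors $\mathbf e_0,\mathbf e_1$ in a new orthogonal summand, used only for this wire, and set
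\[
z_j:=v_1(X_j)+\sqrt{R_1}\,\mathbf e_j\quad(j=0,1),\qquad\ell:=\|z_1-z_0\|^2\le2\ell_l.
\]
The bound on $\ell$ uses \eqref{eq:slope} for $q_1$. Embed $L_2[0,\ell]$ isometrically, sending the constant function $1$ to $z_1-z_0$ and the mean-zero functions to another new orthogonal summand.

Fix a smooth nondecreasing $1$-Lipschitz function $\eta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[2,\infty)$. For a point $x$ of the wire, with first coordinate $x_1$, define
\[
v'(x):=z_0+g_x,\qquad g_x(s):=\eta\Bigl(\frac{x_1-16s}{r'}\Bigr)\quad(0\le s\le\ell).
\]
The functions $g_x$ increase with $x_1$, and each is $\{0,1\}$-valued outside an interval of length $r'/8$. The two ends of the wire map to $z_0$ and $z_1$.

Let $q'$ be the kernel of $v'$. Every link has $q'\le r'+R_1\le(M')^{-100}$, which completes (P4). The map $v'$ is bounded by $M'$ and is $O((r')^{-2})$-smooth on each cell, which gives (P2). By \eqref{eq:dist},
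\[
\av(Z')\ge\frac{\av(Z)-KR}{\lambda(1+|\nu|)^2}\ge(1-O(\eps))\av(Z).
\]

\emph{The defect bound.}
It remains to verify (P3) with parameter $r'$ for a triple $x,y,z$. The defect is symmetric in $x$ and $z$, so there are three cases. Note that $v'(z)$ is the sum of a point $\bar z$ of the convex hull of $v_1(Z_1)$ and, if $z$ lies in a wire, a vector in the summands added for that wire.

\emph{Case 1: $x$ and $y$ share a main cell.} If $z$ lies in a main cell, apply Lemma~\ref{lem:maincells}. Otherwise, the defect is an affine function of $\bar z$, so it is at most $\Delta_{r'}(|x-y|,\infty)$ by the same lemma.

\emph{Case 2: $x$ and $y$ share a wire.} If $z$ lies outside this wire, then
\[
\langle v'(z)-z_0,z_1-z_0\rangle=\langle\bar z-v_1(X_0),v_1(X_1)-v_1(X_0)\rangle+R_1\ge0,
\]
and the same holds with the indices exchanged. So the projection of $v'(z)-z_0$ onto $L_2[0,\ell]$ is a constant function with value in $[0,1]$, which we denote by $g_z$. For every $z$, we then have
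\[
\df_{q'}(x,y,z)=-2\int_0^\ell(g_x-g_y)(g_z-g_y).
\]
The product is nonnegative wherever $g_y\in\{0,1\}$. Hence, with $a=|x-y|$ and $b=|z-y|$, the defect is at most
\[
\frac{r'}4\min\{1,a/r'\}\min\{1,b/r'\}\le\Delta_{r'}(a,b).
\]

\emph{Case 3: neither $x$ nor $z$ shares a cell with $y$.} Choose an independent uniform threshold in $[0,1]$ for each wire. Round a wire point $x$ to $z_1$ if the mean of $g_x$ exceeds the threshold, and to $z_0$ otherwise. Leave points of main cells unchanged. The rounded vectors have defect at most $R_1$, since the vectors $\sqrt{R_1}\,\mathbf e_j$ and $0$ have nonpositive defects among themselves.

Rounding preserves the expected inner product of two points unless they share a wire. If $x$ and $z$ share a wire and $g_x\le g_z$, including the case $x=z$, then the expected inner product changes by $\int g_x(1-g_z)\le r'/32$. A defect is $2$ times a signed sum of four inner products. So $\df_{q'}(x,y,z)\le R_1+r'\le(M')^{-100}$.

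This proves (P3), and the lemma follows.
\end{proof}

\end{document}
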